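\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

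\begin{document}

\title[Resonance on homogeneous spaces]{Resonance for the loop homology of homogeneous spaces and a question of Eliashberg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hingston and Rademacher showed that for every metric on a sphere the critical level of a loop homology class is a linear function of its degree, up to a bounded error.
We prove a resonance theorem with rational coefficients for every Riemannian metric on every simply connected compact homogeneous space, of any rank.
The degree is replaced by a supremum of valuations on a polynomial subring of the Chas--Sullivan ring.
We deduce a Weyl law for the critical levels.
We also show that Eliashberg's inequality for the degrees of essential classes holds for every metric on simply connected compact Lie groups and on products of simply connected spheres and projective spaces.
On $S^2\times S^4$ its constant cannot be chosen independently of the metric, which answers Eliashberg's question in the negative.
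\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Morse theory assigns a length to each homology class of a free loop space.
Let $M$ be a closed simply connected Riemannian manifold of dimension $n\geq 2$, let $\Lambda M$ be its free loop space and let $\mathcal L$ be the square root of the energy.
Throughout the article homology has rational coefficients.
The \emph{critical level} of $x\in \Ho_\bullet(\Lambda M)$ is
$$ c(x)=\inf\{t>0 \mid x \text{ lies in the image of } \Ho_\bullet(\Lambda M^{\leq t})\},\qquad \Lambda M^{\leq t}=\{\mathcal L\leq t\}. $$
If it is positive, it is the length of a closed geodesic.
One would like to know what the function $c$ can look like for an arbitrary metric.

Gromov showed in \cite{Gro} that in large degrees $c(x)$ is comparable to $\deg x$.
On spheres of dimension at least three Hingston and Rademacher proved the much sharper \emph{resonance theorem} \cite{HR}: for every metric there are constants $\alpha$ and $C$ with $|\alpha\, c(x)-\deg x|\leq C$ for all homogeneous $x\neq0$.
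Cieliebak, Oancea and Shelukhin \cite{COS} extended this to those compact rank one symmetric spaces and coefficient fields which are string point invertible.
The proof for spheres uses two products.
Critical levels are subadditive for the Chas--Sullivan product, and they are superadditive for the Goresky--Hingston product, which is dual to the string topology coproduct.

The second product was also applied to the following question of Eliashberg, see \cite{GH}.
Let $d(t)$ be the largest degree in which $\Ho_\bullet(\Lambda M^{\leq t})\to \Ho_\bullet(\Lambda M)$ is non-zero.
Is there a constant $C$, independent of the metric, such that
\begin{equation}\label{eq_eliashberg}
 d(t_1+t_2)\leq d(t_1)+d(t_2)+C\qquad\text{for all } t_1,t_2>0\,?
\end{equation}
Goresky and Hingston proved \eqref{eq_eliashberg} when their ring is finitely generated, as it is for spheres.
Stegemeyer's computation of the coproduct \cite{Ste22} shows that the rational ring is finitely generated for $\mathbb CP^n$ and $\mathbb HP^n$ too.

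In higher rank this method is not available.
The coproduct vanishes on simply connected compact Lie groups of rank at least two, see \cite{Ste21}.
Moreover, $c(x)$ is no longer close to a function of the degree, as the product of two round three-spheres shows.
The goal of this article is to find and prove the form which resonance takes in arbitrary rank.

We consider the manifolds with a pure minimal Sullivan model and call them \emph{pure}, see Definition \ref{def_pure}.
All simply connected compact homogeneous spaces are pure, and so in particular are all simply connected compact symmetric spaces.
The \emph{rank} of a pure manifold is $r=\dim \pi_{\mathrm{odd}}(M)\otimes\QQ$.
Its Chas--Sullivan ring $\Ho_{\bullet+n}(\Lambda M)$ is a finitely generated module over a polynomial subring $S=\QQ[\theta_1,\dots,\theta_r]$, which does not depend on the metric.
We make no assumption of symmetry or non-degeneracy on the metric.

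\begin{thm}[Theorem \ref{thm_resonance}]
For every Riemannian metric on a pure manifold there is a constant $C$ such that
$$ \bar c(f)\leq c(f)\leq \bar c(f)+C\quad\text{for all } f\in S,\qquad\text{where}\quad \bar c(f)=\lim_{k\to\infty}\frac{c(f^k)}{k}. $$
Moreover, $\bar c(f)=\sup_\Gamma \deg_\Gamma(f)/\varphi(\Gamma)$ for $f\neq 0$.
Here $\Gamma$ runs through the prime divisors at infinity of affine $r$-space, $\deg_\Gamma$ is the normalized order of the pole along $\Gamma$, and $\varphi$ is a function determined by the metric which lies between two positive constants.
\end{thm}

Thus $c(f^k)=k\,\bar c(f)+O(1)$, with one constant for all $f$ and $k$.
For $r=1$ there is only one divisor at infinity and we recover the linear relation between level and degree.
The theorem has the following two applications.

\begin{thm}[Theorem \ref{thm_weyl}]
For every metric on a pure manifold of rank $r$ there is a number $v>0$ such that the image of $\Ho_\bullet(\Lambda M^{\leq t})\to\Ho_\bullet(\Lambda M)$ has dimension $v\,t^r+o(t^r)$.
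\end{thm}

\begin{thm}[Theorems \ref{thm_positive} and \ref{thm_negative}]
Assume that $\Ho^\bullet(M)$ is a tensor product of algebras with one generator.
Then for every metric there are $\alpha>0$ and $C$ with $|d(t)-\alpha t|\leq C$ for all $t>0$.
Hence \eqref{eq_eliashberg} holds with a constant depending on the metric.
For $M=S^2\times S^4$ there is no constant for which \eqref{eq_eliashberg} holds for all metrics.
\end{thm}

The assumption holds for simply connected compact Lie groups and for products of simply connected spheres and projective spaces.
We do not know whether \eqref{eq_eliashberg} holds on every closed manifold if $C$ may depend on the metric.

Our substitute for the coproduct is the fact that the geodesic flow acts invertibly on sheaves, which is due to Guillermou, Kashiwara and Schapira \cite{GKS}.
We use it to control the endomorphisms of a sheaf, and from these the endomorphisms of its stalks.
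This idea is adapted from the proofs of Viterbo's spectral bound on homogeneous spaces by Guillermou and Vichery \cite{GV} and by Viterbo \cite{Vit}.
We apply it with coefficients in the Rees ring of $S$, and this turns the length filtration into divisors on blow-ups of projective space.
The bounded error in our theorem is an analogue of Burago's theorem on the stable norm \cite{Bur}.

The article is structured as follows.
In Section \ref{sec_kernel} we express critical levels by means of a sheaf on $M\times M$, and in Section \ref{sec_pure} we introduce the action of $S$.
The central step is the factorization theorem of Section \ref{sec_factor}.
It is translated into divisors in Section \ref{sec_divisors}.
Section \ref{sec_resonance} contains the resonance theorem and the Weyl law, and Section \ref{sec_eliashberg} deals with Eliashberg's question.
An algebraic lemma from Section \ref{sec_divisors} is proved in Appendix \ref{appendix}.

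\section{Critical levels and the chain kernel}\label{sec_kernel}

In this section we rewrite the approximation of paths by broken geodesics in terms of sheaves.
A sheaf is an object of the derived $\infty$-category of sheaves of $\QQ$-vector spaces, and all functors are derived.
We refer to \cite{KS} for the operations on sheaves.
Fix an orientation of $M$.

For a manifold $U$ with a map $f\colon U\to M\times M$ we put $[U]=f_!\,\omega_U[-2n]$, where $\omega_U$ is the dualizing complex.
This is covariant and homotopy invariant for continuous maps over $M\times M$.
If $f$ is a submersion, the stalks of $[U]$ are the chain complexes of the fibers.
For sheaves $G,G'$ on $M\times M$ we define
$$ G*G'=p_{13!}(p_{12}^*G\otimes p_{23}^*G')[n]\qquad\text{and}\qquad \Tr G=\Gamma(\Delta,G|_\Delta)[n], $$
where $\Delta$ is the diagonal.
The unit of the convolution is $\delta=[\Delta]$.

Choose a small $\epsilon>0$, such that in particular $4\epsilon$ is less than the convexity radius, and let
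$$ U_k=\{(x_0,\dots,x_k)\in M^{k+1}\mid \mathrm d(x_{i-1},x_i)<\epsilon\text{ for all } i\}. $$
We map $U_k$ to $M\times M$ by the end points.
We call $K=[U_1]$ the \emph{chain kernel}.
Its convolution powers are $K^k=[U_k]$, and the inclusion $\Delta\subseteq U_1$ gives a morphism $\eta\colon\delta\to K$.
A subset of $M\times M$ is \emph{small} if it lies in a product $O\times O'$ of open sets of diameter less than $\epsilon$.

\begin{lemma}\label{lem_kernel}
The chain kernel has the following properties.
\begin{enumerate}
\item It is invertible with respect to convolution.
\item The morphisms $\eta*K$ and $K*\eta$ from $K$ to $K^2$ are homotopic.
\item For every sheaf $G$, the restriction of $\eta*G*\eta\colon G\to K*G*K$ to a small open set factors through a constant sheaf, naturally in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to shifts, the constant sheaves on $\{\mathrm d<\epsilon\}$ and on $\{\mathrm d\leq\epsilon\}$ are the quantizations of the geodesic flow at the times $\pm\epsilon$ and are inverse to each other, see \cite[Example 3.11]{GKS} and \cite{PS}.
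This is (1).
The morphisms in (2) are induced by $(x,y)\mapsto(x,x,y)$ and $(x,y)\mapsto(x,y,y)$.
Moving the middle point along the minimal geodesic gives a homotopy.
For (3), note that over $O\times M$ the morphism $\eta$ factors through $[O\times O]$.
So over $O\times O'$ the morphism $\eta*G*\eta$ factors through the constant sheaf with stalk $\Gamma_c(O\times O',G)[2n]$.
\end{proof}

Let $K^\infty$ be the colimit of $K\to K^2\to\cdots$.
It is locally constant by (3).
Since $\epsilon$-balls are contractible, $\eta$ induces isomorphisms $K^\infty\cong K^k*K^\infty$.
By (2) they identify the morphism $K^k\to K^k*K^\infty$ with the canonical one.

\begin{lemma}\label{lem_levels}
The sheaf $K^\infty$ is the local system of fiberwise chains of the path fibration over $M\times M$.
In particular $\Ho_\bullet(\Tr K^\infty)=\Ho_\bullet(\Lambda M)$.
A class $x$ satisfies $c(x)<k\epsilon$ if and only if it lies in the image of $\Ho_\bullet(\Tr K^k)$.
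In this case it has degree at most $nk$.
\end{lemma}
\begin{proof}
Joining consecutive points by minimal geodesics maps $U_k$ to the space of paths with $\mathcal L<k\epsilon$.
Conversely, such a path has length less than $k\epsilon$, and dividing it into $k$ pieces of equal length gives a point of $U_k$.
Both maps are continuous and preserve end points.
The pieces lie in convex balls, so the resulting broken geodesic is homotopic to the given path with fixed end points, continuously in the path.
As in the usual finite-dimensional approximation, the telescope of the $U_k$ is fiberwise weakly equivalent to the path space.
By base change $\Tr K^k$ is the chain complex of the $nk$-dimensional manifold $\{x_0=x_k\}\subseteq U_k$.
The two maps above show that its homology and that of $\{\mathcal L<k\epsilon\}$ have the same image in $\Ho_\bullet(\Lambda M)$.
\end{proof}

\section{Pure manifolds}\label{sec_pure}

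In this section we let a polynomial ring act on $K^\infty$ and extend $K^\infty$ over its Rees ring.

\begin{definition}\label{def_pure}
A closed simply connected manifold $M$ is \emph{pure of rank $r$} if it has a minimal model $\QQ[a_1,\dots,a_l]\otimes\Lambda(y_1,\dots,y_r)$ with $a_j$ of even degree, $y_i$ of odd degree, $da_j=0$ and $dy_i=q_i(a)$.
It is \emph{of product type} if $\Ho^\bullet(M)$ is a tensor product of algebras with one generator.
\end{definition}

A simply connected compact homogeneous space is pure, as one sees by cancelling the contractible pairs in its Cartan model, see \cite[\S\S 15, 32]{FHT}.
The minimal model of a manifold of product type is a tensor product of models $(\Lambda(y),0)$ and $(\QQ[a]\otimes\Lambda(y),\,dy=a^{e+1})$, so it is pure as well.

From now on $M$ is pure.
Let $S=\QQ[\theta_1,\dots,\theta_r]$, where $\theta_i$ has the positive even homological degree $\deg y_i-1$.
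Modules over $S$ are differential graded.

\begin{lemma}\label{lem_action}
The sheaf $K^\infty$ is a local system of $S$-modules with the following properties.
\begin{enumerate}
\item Its stalk $\mathrm C_\bullet(\Omega M)$ is free of finite rank, with a basis containing $1$. The classes $\theta_i\cdot 1\in\Ho_\bullet(\Omega M)$ are primitive.
\item The map $S[n]\to\Tr K^\infty$, $f\mapsto f\cdot[M]$, is the inclusion of a direct summand.
\item If $M$ is of product type, then $\Tr K^\infty$ is a finite direct sum of shifts of modules $S_Y=S/(\theta_i\mid i\notin Y)$ with $Y\subseteq\{1,\dots,r\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $q_i(a')-q_i(a)=\sum_jq_{ij}(a,a')(a'_j-a_j)$.
The relative model of the path fibration is obtained from the model of $M\times M$ by adjoining generators $\bar a_j$ and $\bar y_i$ with
$$ d\bar a_j=a_j'-a_j,\qquad d\bar y_i=y_i'-y_i-\sum\nolimits_jq_{ij}\,\bar a_j. $$
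The operators $\theta_i=\partial/\partial\bar y_i$ commute with $d$ and with each other, and they are linear over the model of the base.
By the Eilenberg--Moore theorem they define an action of $S$ on the local system of fiberwise cochains, and dually on $K^\infty$.

The homology of the stalk is the graded dual of $\Lambda(\bar a)\otimes\QQ[\bar y]$.
This is free over $S$ on the dual of $\Lambda(\bar a)$.
The class $\theta_i\cdot1$ vanishes on decomposable elements, so it is primitive.
This proves (1).
Restricting from $\Delta$ to a point and taking the coefficient of $1$ gives the retraction required in (2).

The module $\Tr K^\infty$ is dual to the model obtained by setting $a'=a$ and $y'=y$.
For (3) it suffices to consider one tensor factor.
For $\Lambda(y)$ we get a free module of rank two.
For $dy=a^{e+1}$ we get the dual of $\QQ[a]/(a^{e+1})\otimes\Lambda(\bar a)\otimes\QQ[\bar y]$ with the differential $-(e+1)a^e\bar a\,\partial/\partial\bar y$.
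This is the sum of a free module and of a shift of the cone of $\theta$.
\end{proof}

We have $\Ho_{\bullet+n}(\Lambda M)=\End_\bullet(K^\infty)$, which is the Hochschild cohomology of $\mathrm C_\bullet(\Omega M)$, and composition corresponds to the Chas--Sullivan product, see \cite{CJ,FT}.
So (2) identifies $S$ with a subring of the Chas--Sullivan ring.
We write $c(f)$ for $c(f\cdot[M])$.

Now let $R=\QQ[h,z_1,\dots,z_r]$, where $h$ has homological degree $0$ and $z_i$ has the degree of $\theta_i$.
We give $R$ a second grading, called \emph{weight}, in which all variables have weight one.
An $R$-module is a differential graded module with a weight grading.
For a module or a sheaf of modules $G$ we write $G_m$ for the part of weight $m$ and $G(m)$ for the shift in weight.
We put
$$ G_\infty=\colim\big(G_0\xrightarrow{h}G_1\xrightarrow{h}\cdots\big). $$
This is an $S$-module with $\theta_i=z_i/h$.
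An $R$-module is \emph{finite} if it is a finite iterated extension of modules $R(m)[i]$.

Choose a real analytic structure on $M$ and a subanalytic triangulation of $M\times M$ such that $\Delta$ is a subcomplex and all open stars $O_\sigma$ are small.
A sheaf of $R$-modules is \emph{finite} if it is a finite iterated extension of sheaves $R_{O_\sigma}(m)[i]$.
For a sheaf $G$ which is constructible for the triangulation, $\Gamma(O_\sigma,G)$ is the stalk at $\sigma$.
Therefore, for finite sheaves $G$ and $G'$ the module $\RHom(G,G')$ is finite and
\begin{equation}\label{eq_localization}
\RHom(G,G')_\infty=\RHom_S(G_\infty,G'_\infty).
\end{equation}

\begin{lemma}\label{lem_lattice}
There is a finite sheaf $J$ with $J_\infty=K^\infty$.
It has the following properties.
\begin{enumerate}
\item The morphism $\delta\to K^\infty$ factors through some $J_m$, and each $J_m\to K^\infty$ factors through some $K^k$.
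\item Some power of $h$ acts as zero on the cone of $J\to K*J*K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaf $K^\infty$ is built from finitely many cells $S_{O_\sigma}[i]$.
By \eqref{eq_localization} each attaching map lifts to $R$ after a shift in weight.
This gives $J$.

The functor $\Hom(\delta,-)$ is a finite limit of stalks on constructible sheaves, which gives the first half of (1).
By Lemma \ref{lem_kernel}(3) the morphisms $K^k\to K^{k+2}$ factor through constant sheaves over $O_\sigma$.
Hence $\colim_k\Gamma(O_\sigma,K^k)=\Gamma(O_\sigma,K^\infty)$.
Since $J_m$ is built from finitely many sheaves $\QQ_{O_\sigma}[i]$, the second half follows.

For (2), let $x\in M\times M$.
Choose a subanalytic open set $B$ which contains the product of the closed $\epsilon$-balls at $x$ and lies in the product of the $2\epsilon$-balls.
Then $K^\infty$ is constant on $B$.
After refining the triangulation, \eqref{eq_localization} holds on $B$.
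So there are morphisms in both directions between $J|_B$ and a constant sheaf whose compositions are powers of $h$.
Near $x$ the sheaf $K*J*K$ depends only on $J|_B$, and for a constant sheaf the cone in (2) vanishes.
Thus the cone is locally annihilated by a power of $h$.
The claim follows from the Mayer--Vietoris triangles of a finite cover.
\end{proof}

We put $E=\Tr J$.
This is a finite module with $\Ho_\bullet(E_\infty)=\Ho_\bullet(\Lambda M)$.
In particular $\Ho_\bullet(\Lambda M)$ is finitely generated over $S$.

\begin{remark}
We outline the next steps.
By Lemma \ref{lem_lattice}(1) the sheaves $K^k*J$ determine all critical levels up to a bounded error.
We shall see that up to bounded powers of $h$, convolving $J$ with $K^k$ is the same as tensoring it with an invertible module.
On a blow-up of projective space this module becomes a line bundle.
Whether a polynomial is a section of a line bundle is decided by its pole orders, and these are homogeneous under taking powers.
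\end{remark}

\section{The factorization theorem}\label{sec_factor}

In this section we study the sheaves $K^k*J$ for all $k$ at once.
To keep the estimates uniform we work with sequences.

Let $B$ be a manifold.
A sequence $G=(G^k)_{k\geq1}$ of sheaves of $R$-modules on $B$ is \emph{negligible} if there is one $m$ such that $h^m\colon G^k\to G^k(m)$ is null-homotopic for all $k$.
These sequences form a thick subcategory.
We let $\cD(B)$ be the idempotent completion of the Verdier quotient and write $\cD=\cD(\mathrm{pt})$.
The morphisms between two sequences in the quotient are
$$ \Hom_{\cD(B)}(G,G')=\colim_m\prod_k\Hom\big(G^k,G'^k(m)\big). $$
An $R$-linear exact functor applied termwise preserves negligible sequences, even if the functor depends on $k$.
So tensor products, $\RHom$, stalks, $\Tr$ and convolutions are defined on these categories.
The same holds for the functor $G\mapsto G_\infty=(G^k_\infty)_k$.
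We regard a single sheaf as a constant sequence, and we use the same notation for sequences indexed by pairs $(k,l)$.

\begin{definition}
An object of $\cD$ is \emph{tame} if it lies in the thick subcategory generated by the constant sequence $R$.
\end{definition}

\begin{lemma}\label{lem_tame}
The functor $X\mapsto X_\infty$ is fully faithful on tame objects.
If $G,G'\in\cD(B)$ and $\RHom(G,G')$ is tame, then every morphism $G_\infty\to G'_\infty$ is induced by a unique morphism $G\to G'$.
\end{lemma}
\begin{proof}
In a fixed homological degree the map $R_m\to S$ is bijective for large $m$, because the $\theta_i$ have positive degree.
So the functor is fully faithful on the shifts of $R$, and hence on all tame objects.
For the second claim apply this to the morphisms from $R$ to $\RHom(G,G')$.
This identifies the morphisms $G\to G'$ with the elements of $\RHom(G,G')_\infty$.
We shall only use the claim for summands of sequences $G,G'$ for which \eqref{eq_localization} holds termwise, and we include this among the assumptions.
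\end{proof}

We call $G\in\cD(M\times M)$ \emph{uniformly locally constant} if its restriction to each $O_\sigma$ is a retract of a sequence of constant sheaves.
In this case the restrictions from $\Gamma(O_\sigma,G)$ to smaller stars and to stalks are isomorphisms in $\cD$.
So $G$ defines a local system $\bar G$ on $M\times M$ with values in $\cD$.
If $G'$ is uniformly locally constant too, then
\begin{equation}\label{eq_limit}
\RHom(G,G')=\lim_\sigma \RHom\big(G|_{O_\sigma},G'|_{O_\sigma}\big)=\lim_{M\times M}\RHom(\bar G,\bar G').
\end{equation}
Indeed, the limit is finite, and over one star the identification holds for constant sheaves and hence for their retracts.

The sequence we are interested in is
$$ F=(K^k*J)_{k\geq1}. $$
By Lemma \ref{lem_kernel}(2) the morphism $F\to K*F*K$ is obtained by convolving $J\to K*J*K$ with $K^k$.
It is therefore an isomorphism in $\cD(M\times M)$ by Lemma \ref{lem_lattice}(2).
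Lemma \ref{lem_kernel}(3) now shows that $F$ and $J$ are uniformly locally constant.
In the same way $F\to K*F$ is an isomorphism, so each single term of $F$ differs from $J$ by a sheaf annihilated by a power of $h$.
Hence \eqref{eq_localization} holds termwise for all sequences considered below.
Fix $p\in M$ and let $W\in\cD$ be the stalk of $F$ at $(p,p)$.

Let $A=\mathrm C_\bullet(\Omega(M\times M))$.
A local system $\mathcal V$ on $M\times M$ with values in a $\QQ$-linear stable $\infty$-category is an $A$-module in this category.
By Lemma \ref{lem_action} the ring $S\otimes S$ acts on the bimodule $A$, and $\Ho_\bullet(A)$ is free of finite rank over it.
We denote its generators by $\vartheta_1,\dots,\vartheta_{2r}$.
Each $\vartheta_j$ defines a natural endomorphism $\vartheta_j(\mathcal V)$ of every such local system.
On the stalk this is the action of the primitive class $\vartheta_j\cdot1\in\Ho_\bullet(A)$.

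\begin{lemma}\label{lem_vanishing}
If $\lim\mathcal V=0$ and all $\vartheta_j$ act nilpotently on the stalk of $\mathcal V$, then $\mathcal V=0$.
\end{lemma}
\begin{proof}
Put $A_0=A$, let $A_j$ be the cone of $\vartheta_j$ on $A_{j-1}$, and let $\mathcal V_j=\RHom_A(A_j,\mathcal V)$.
Then $\mathcal V_0$ is the stalk and $\mathcal V_j$ is the fiber of $\vartheta_j$ on $\mathcal V_{j-1}$.
By induction all generators act nilpotently on all $\mathcal V_j$.
The module $A_{2r}$ has finite-dimensional homology.
As $\Ho_0(A)=\QQ$, its Postnikov filtration builds it from finitely many shifts of the trivial module $\QQ$.
Since $\RHom_A(\QQ,\mathcal V)=\lim\mathcal V$, we get $\mathcal V_{2r}=0$.
If $\mathcal V_j=0$, then $\vartheta_j$ is both invertible and nilpotent on $\mathcal V_{j-1}$, so $\mathcal V_{j-1}=0$.
\end{proof}

\begin{prop}\label{prop_key}
The object $\RHom(W,W)$ is tame.
\end{prop}
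\begin{proof}
Since $K$ is invertible, $\RHom(F,F)$ is the constant sequence $\RHom(J,J)$, which is tame.
Let $\mathcal V$ be the image of the local system $\RHom(\bar F,\bar F)$ in the Verdier quotient of $\cD$ by the tame objects.
By \eqref{eq_limit} we have $\lim\mathcal V=0$.
By Lemma \ref{lem_vanishing} it remains to show that each generator $\vartheta$ acts nilpotently on $\RHom(W,W)$.

Consider first the local system of $S$-modules $K^\infty$.
On the homology $\Ho_\bullet(\Omega M)$ of its stalk, $\vartheta$ acts by left or right multiplication with a class $\pm\theta_i\cdot1$.
Since $S$ acts by bimodule maps, this is multiplication by the scalar $s=\pm\theta_i$.
The stalk is free, so the $S$-linear endomorphism $\vartheta(K^\infty)-s$ is null-homotopic on it.
It is therefore null-homotopic on each member of a finite open cover, and hence nilpotent.
All terms of $F_\infty$ are equal to $K^\infty$, so Lemma \ref{lem_tame} shows that $\vartheta(\bar F)-s$ is nilpotent.

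By the Cartan--Serre theorem a multiple of the primitive class $\vartheta\cdot1$ is spherical.
Hence $\vartheta$ acts on $\RHom(W,W)$ by the commutator with its action on $W$.
The scalar $s$ drops out of the commutator, and the commutator with a nilpotent endomorphism is nilpotent.
\end{proof}

Let $V=\QQ\oplus\QQ[1]$.
This factor only serves to replace a summand in $\cD$ by an actual sequence.

\begin{theorem}\label{thm_factor}
There are finite $R$-modules $P^k$ with $P^k_\infty=S\otimes V$ and isomorphisms modulo negligible sequences
\begin{align}
(K^k*J)\otimes V&\cong J\otimes_RP^k,\label{eq_one}\\
\RHom(P^k,P^k)&\cong R\otimes\End(V),\label{eq_two}\\
P^{k+l}\otimes V&\cong P^k\otimes_RP^l.\label{eq_three}
\end{align}
The functor $(-)_\infty$ takes them to the obvious identifications.
\end{theorem}
\begin{proof}
Each term of $W_\infty$ is the free module $\mathrm C_\bullet(\Omega M)$.
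By Proposition \ref{prop_key} and Lemma \ref{lem_tame} the projection onto $S\cdot1$ lifts to an idempotent of $W$.
Let $N\in\cD$ be its image.
Then $N_\infty=S$ and $\RHom(N,N)$ is tame.
The unit $R\to\RHom(N,N)$ is an isomorphism by Lemma \ref{lem_tame}.

The objects $F$ and $J\otimes_RN$ are uniformly locally constant, and their stalks lie in the thick subcategory generated by $W$.
By \eqref{eq_limit} and Proposition \ref{prop_key} all four objects $\RHom$ between them are tame.
So the identity of $K^\infty$ lifts to mutually inverse morphisms, and
$$ F\cong J\otimes_RN. $$
Applying this twice gives, as sequences in $(k,l)$,
$$ J\otimes_RN^{k+l}\cong K^k*(K^l*J)\cong (K^k*J)\otimes_RN^l\cong J\otimes_RN^k\otimes_RN^l. $$
The stalk of $J$ is isomorphic in $\cD$ to a free module.
So $N^{k+l}$ and $N^k\otimes_RN^l$ are both summands of $W^{k+l}$, and Lemma \ref{lem_tame} lifts the identity of $S$ to an isomorphism between them.

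It remains to show that $N\otimes V$ is isomorphic to a sequence of finite modules.
Define $U_k'$ like $U_k$, with $(1+\frac1k)\epsilon$ in place of $\epsilon$.
Evaluating broken geodesics at the times $\frac i{k+1}$ gives a map $U_k'\to U_{k+1}$.
On $U_k$ it is homotopic to the map which repeats a point, by linear interpolation of the times.
So $K^k\to K^{k+1}$ factors through $[U'_k]$.
Up to a shift, the stalk of $K^k*J$ at $(p,p)$ is the compactly supported cohomology of $U_k\cap\{x_0=p\}$ with coefficients in the pullback of $J$ under $x\mapsto(x_k,p)$, and likewise for $U_k'$.
The closure of $U_k$ lies in $U_k'$, so there is a subanalytic open set between the two.
Its compactly supported cohomology with these coefficients is a finite module.
Hence $W^k\to W^{k+1}$ factors through a finite module $Q^k$.

The morphism $(W^k)\to(W^{k+1})$ is an isomorphism in $\cD$.
So $W$, and with it $N$, is a retract of $Q=(Q^k)$.
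Let $e$ be an idempotent of $Q$ with image $N$.
The cone of $1-e$ is represented by a sequence $P$ of finite modules and is isomorphic to $N\oplus N[1]=N\otimes V$.
\end{proof}

\section{Divisors at infinity}\label{sec_divisors}

In this section we use Theorem \ref{thm_factor} to express critical levels by pole orders.
From now on $C$ denotes constants which may depend on the metric and on the choices made so far, but not on $k$, $l$, $t$ or the homology class under consideration.

Fix a non-empty set $Y\subseteq\{1,\dots,r\}$.
Let $R_Y=R/(z_i\mid i\notin Y)$ and let $\PP$ be the projective space of $R_Y$ with respect to the weight.
Let $H=\{h=0\}$ and $\Aff=\PP\smallsetminus H=\operatorname{Spec}S_Y$.
If we reduce the homological grading modulo two, an $R_Y$-module defines a two-periodic complex of quasi-coherent sheaves on $\PP$.
We write $\mathbb H$ for its hypercohomology, computed with a finite affine cover.
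In particular $P^k\otimes_RR_Y$ defines a complex of vector bundles $\mathcal P^k$ with $\mathbb H(\Aff,\mathcal P^k)=S_Y\otimes V$.

\begin{definition}
A polynomial $f\in S_Y$ is \emph{$(k,m)$-integral} if $f\otimes1$ lies in the image of the restriction $\mathbb H(\PP,\mathcal P^k(mH))\to S_Y\otimes V$.
\end{definition}

Fix morphisms of $S$-modules $\iota\colon S_Y\to E_\infty$ and $\rho\colon E_\infty\to S_Y$ of arbitrary degrees.

\begin{lemma}\label{lem_dictionary}
\begin{enumerate}
\item There is an $m_0$ such that $\rho(x)$ is $(k,m_0)$-integral whenever $c(x)<k\epsilon$.
\item For every $m$ there is a constant $C_m$ such that $c(\iota f)\leq k\epsilon+C_m$ whenever $f$ is $(k,m)$-integral.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $T^k=\Tr(K^k*J)$.
The modules $R_Y$ and $E$ are finite, so $\iota$ and $\rho$ lift to $R$ after a shift in weight.
Together with the trace of \eqref{eq_one} this gives morphisms
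$$ T^k\to (P^k\otimes_RR_Y)(m_1)\qquad\text{and}\qquad P^k\otimes_RR_Y\to T^k(m_1), $$
with $m_1$ independent of $k$, which induce $x\mapsto\rho(x)\otimes1$ and $f\otimes 1\mapsto\iota f$.

If $c(x)<k\epsilon$, then $x$ comes from $\Tr K^k$ by Lemma \ref{lem_levels}.
By Lemma \ref{lem_lattice}(1) it comes from a fixed weight of $T^k$.
This proves (1).

The module $T^k$ is a finite iterated extension of tensor products of rational chain complexes with modules $R(w)$.
The weights $w$ are those of the cells of $J$ and do not depend on $k$.
So for all sufficiently large $m'$, independently of $k$, the hypercohomology of $T^k(m')$ on $\operatorname{Proj}R$ is the homology of $T^k_{m'}=\Tr(K^k*J_{m'})$.
If $f$ is $(k,m)$-integral, then $\iota f$ comes from this group for an $m'$ depending only on $m$.
By Lemma \ref{lem_lattice}(1) it comes from $\Tr K^{k+k'}$ with $k'$ depending only on $m$.
Now (2) follows from Lemma \ref{lem_levels}.
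\end{proof}

A \emph{model} is a smooth projective variety $Z$ with a birational morphism $\pi\colon Z\to\PP$ which is an isomorphism over $\Aff$.
We denote the pullback of $H$ again by $H$, and the relative canonical divisor by $K_{Z/\PP}$.
A \emph{prime divisor at infinity} is a component $\Gamma$ of $H$ on some model.
Two of them are identified if they define the same valuation $\ord_\Gamma$.
For $f\in S_Y\smallsetminus\{0\}$ and a divisor $D$ on a model we put
$$ \deg_\Gamma f=-\frac{\ord_\Gamma f}{\ord_\Gamma H}\qquad\text{and}\qquad D(\Gamma)=\frac{\ord_\Gamma D}{\ord_\Gamma H}. $$
Then $\deg_Hf$ is the ordinary degree of $f$, and we have $\deg_\Gamma f\leq\deg_Hf$ and $\max_{i\in Y}\deg_\Gamma\theta_i=1$.

\begin{lemma}\label{lem_divisors}
There are models $Z_k$, divisors $D_k$ on $Z_k$ supported at infinity and an integer $C_0$ with the following properties.
\begin{enumerate}
\item If $f\neq0$ is $(k,m)$-integral, then $\dv f+D_k+mH\geq0$.
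\item If $\dv f+D_k+mH+K_{Z_k/\PP}\geq0$, then $f$ is $(k,m+C_0)$-integral.
\item $|D_{k+l}(\Gamma)-D_k(\Gamma)-D_l(\Gamma)|\leq C_0$ for all $k$, $l$ and $\Gamma$.
\end{enumerate}
\end{lemma}

This lemma uses only \eqref{eq_two} and \eqref{eq_three} and is proved in Appendix \ref{appendix}.
By (3) the limit $\varphi(\Gamma)=\lim_kD_k(\Gamma)/(k\epsilon)$ exists and satisfies
\begin{equation}\label{eq_phi}
|D_k(\Gamma)-k\epsilon\,\varphi(\Gamma)|\leq C_0.
\end{equation}
The case $k=1$ shows that $\varphi$ is bounded above.
It also has a positive lower bound $\varphi_0$.
To see this, let $\rho$ be the retraction of Lemma \ref{lem_action}(2) followed by $S\to S_Y$, and let $m_0$ be as in Lemma \ref{lem_dictionary}.
Put $j=m_0+C_0+1$ and choose $k$ with $c(\theta_i^j)<k\epsilon$ for all $i$.
Lemma \ref{lem_divisors}(1) gives $j\leq D_k(\Gamma)+m_0$, and hence $k\epsilon\,\varphi(\Gamma)\geq1$ for all $\Gamma$.

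We define $\bar c_Y(0)=0$ and
$$ \bar c_Y(f)=\sup_\Gamma\frac{\deg_\Gamma f}{\varphi(\Gamma)}\qquad\text{for } f\in S_Y\smallsetminus\{0\}. $$
Since the $\ord_\Gamma$ are valuations, we have
\begin{equation}\label{eq_rules}
\bar c_Y(f^k)=k\,\bar c_Y(f),\quad \bar c_Y(fg)\leq\bar c_Y(f)+\bar c_Y(g),\quad \bar c_Y(f+g)\leq\max\{\bar c_Y(f),\bar c_Y(g)\}.
\end{equation}
Moreover, for $f\neq0$,
\begin{equation}\label{eq_compare}
\deg_Hf/\varphi(H)\leq\bar c_Y(f)\leq\deg_Hf/\varphi_0 .
\end{equation}

\begin{prop}\label{prop_main}
For all $\iota$ and $\rho$ as above there is a constant $C$ such that
$$ \bar c_Y(\rho x)\leq c(x)+C\qquad\text{and}\qquad c(\iota f)\leq\bar c_Y(f)+C $$
for all $x\in\Ho_\bullet(\Lambda M)$ and $f\in S_Y$.
\end{prop}
\begin{proof}
We may assume that $\rho x$ and $f$ are non-zero.
Choose $k$ with $c(x)<k\epsilon\leq c(x)+\epsilon$.
Lemma \ref{lem_dictionary}(1), Lemma \ref{lem_divisors}(1) and \eqref{eq_phi} give $\deg_\Gamma(\rho x)\leq k\epsilon\,\varphi(\Gamma)+C_0+m_0$.
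Dividing by $\varphi(\Gamma)\geq\varphi_0$ proves the first inequality.

Now choose $k$ with $\bar c_Y(f)<k\epsilon\leq\bar c_Y(f)+\epsilon$.
Then $\dv f+D_k+C_0H\geq0$ by \eqref{eq_phi}.
Since $K_{Z_k/\PP}$ is effective, $f$ is $(k,2C_0)$-integral by Lemma \ref{lem_divisors}(2).
Lemma \ref{lem_dictionary}(2) gives the second inequality.
\end{proof}

\section{The resonance theorem}\label{sec_resonance}

In this section we take $Y=\{1,\dots,r\}$ and write $\bar c=\bar c_Y$.

\begin{theorem}\label{thm_resonance}
Let $M$ be a pure manifold with any Riemannian metric.
There is a constant $C$ such that for all non-zero $f\in S$
$$ \lim_{k\to\infty}\frac{c(f^k)}k=\bar c(f)=\sup_\Gamma\frac{\deg_\Gamma f}{\varphi(\Gamma)}\qquad\text{and}\qquad \bar c(f)\leq c(f)\leq\bar c(f)+C. $$
\end{theorem}
\begin{proof}
Proposition \ref{prop_main}, applied to the summand of Lemma \ref{lem_action}(2), gives $|c(f)-\bar c(f)|\leq C$.
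Applying this to $f^k$ and using \eqref{eq_rules} gives the limit.
Critical levels are subadditive for the Chas--Sullivan product, see \cite{GH}.
Hence $c(f^k)\leq k\,c(f)$ and $\bar c(f)\leq c(f)$.
\end{proof}

Let $b(t)$ be the dimension of the image of $\Ho_\bullet(\Lambda M^{\leq t})\to\Ho_\bullet(\Lambda M)$.
It counts the critical levels up to $t$ with multiplicity.

\begin{theorem}\label{thm_weyl}
For every metric on a pure manifold of rank $r$, the quotient $b(t)/t^r$ converges to a positive number as $t\to\infty$.
\end{theorem}
\begin{proof}
Put $S_{\leq t}=\{f\in S\mid\bar c(f)\leq t\}$.
By \eqref{eq_rules} these are vector spaces with $S_{\leq s}S_{\leq t}\subseteq S_{\leq s+t}$.
By \eqref{eq_compare} the space $S_{\leq t}$ contains all polynomials of degree at most $\varphi_0t$ and only polynomials of degree at most $\varphi(H)t$.
For a multiplicative family with these two bounds, the theory of Newton--Okounkov bodies \cite{KK,LM} shows that $\dim S_{\leq t}/t^r$ converges to some $v_0>0$ along the integers.
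By monotonicity it converges for real $t$.

Let $e\geq1$ be the rank of the $S$-module $\Ho_\bullet(\Lambda M)$.
After inverting all non-zero homogeneous elements of $S$, the module $E_\infty$ becomes a sum of $e$ shifts of the ring.
Clearing denominators we get morphisms $\iota_1,\dots,\iota_e\colon S\to E_\infty$ and $\rho_1,\dots,\rho_e\colon E_\infty\to S$.
In homology $\sum\iota_j$ is injective and the common kernel of the $\rho_j$ is the torsion submodule.
By Lemma \ref{lem_levels} the classes of level at most $t$ have degree $O(t)$, and the torsion submodule has dimension $O(t^{r-1})$ in these degrees.
So Proposition \ref{prop_main} gives
$$ e\dim S_{\leq t-C}\leq b(t)\leq e\dim S_{\leq t+C}+O(t^{r-1}), $$
and the limit is $ev_0$.
\end{proof}

\begin{remark}
If $M$ is of product type, we can describe the level of every class.
Write $x=\sum_\nu x_\nu$ with $x_\nu\in S_{Y_\nu}$ according to Lemma \ref{lem_action}(3), and put $\bar c_\emptyset=0$.
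Proposition \ref{prop_main} gives $|c(x)-\max_\nu\bar c_{Y_\nu}(x_\nu)|\leq C$.
For $r=1$ and homogeneous $x\neq0$ this is the inequality $|\alpha\,c(x)-\deg x|\leq C$ of \cite{HR}, with rational coefficients.
\end{remark}

\section{Eliashberg's question}\label{sec_eliashberg}

In this section we determine the growth of $d(t)$.
The main task is to obtain efficient classes of a given level from efficient classes of a much larger level.
This amounts to extracting an approximate root of a polynomial.
We do so with multiplier ideals, following a method of Esnault and Viehweg \cite{EV} and of Ein, Lazarsfeld and Smith \cite{ELS}.

Let $Y\neq\emptyset$.
For a non-zero $f\in S_Y$ let $|f|$ be the largest homological degree of a monomial of $f$.
This weighted degree is a divisorial valuation up to sign and scale.
More precisely, $|f|=w\deg_{\Gamma_0}f$ for a prime divisor at infinity $\Gamma_0$, where $w=\max_{i\in Y}|\theta_i|$.
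By \eqref{eq_compare} the number
$$ \alpha_Y=\sup\big\{\,|f|/\bar c_Y(f)\;\big|\; f\in S_Y\text{ non-constant}\big\} $$
is positive and finite.

\begin{lemma}\label{lem_root}
Let $\iota\colon S_Y\to E_\infty$ be a morphism.
There is a constant $C$ such that for every $t>0$ there is a non-zero $g\in S_Y$ with $c(\iota g)\leq t+C$ and $|g|\geq\alpha_Yt-C$.
\end{lemma}
\begin{proof}
Choose $f_0$ with $t|f_0|/\bar c_Y(f_0)>\alpha_Yt-1$.
For a large integer $j$ let $f$ be the power of $f_0$ with exponent $\lfloor jt/\bar c_Y(f_0)\rfloor$.
Then
$$ \bar c_Y(f)\leq jt\qquad\text{and}\qquad |f|/j\geq\alpha_Yt-1 . $$
Let $e=\deg_Hf$ and let $B=\dv f+eH$, an effective divisor of degree $e$ on $\PP$.
Let $\mathcal I$ be the multiplier ideal of $\frac1jB$ and put $m=\lfloor e/j\rfloor$.
We use three facts from \cite[Chapter 9]{Laz}.
\begin{enumerate}
\item[(a)] For each prime divisor $\Gamma$ on a model $Z$ we have $\ord_\Gamma\mathcal I\geq\lfloor\frac1j\ord_\Gamma B\rfloor-\ord_\Gamma K_{Z/\PP}$.
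\item[(b)] By Nadel vanishing, $\Ho^i(\PP,\mathcal I(m'))=0$ if $i>0$ and $m'+\dim\PP+1>e/j$. So $\mathcal I$ is $m$-regular and $\mathcal I(m)$ is globally generated.
\item[(c)] By the subadditivity theorem \cite{DEL}, $\cO(-B)\subseteq\mathcal I^j$.
\end{enumerate}
We regard sections of $\mathcal I(m)$ as polynomials of degree at most $m$.
By (b) and (c) there is a section $g\neq0$ with
$$ \ord_{\Gamma_0}g+m\ord_{\Gamma_0}H=\ord_{\Gamma_0}\mathcal I\leq\tfrac1j\big(\ord_{\Gamma_0}f+e\ord_{\Gamma_0}H\big). $$
Hence $\deg_{\Gamma_0}g\geq\frac1j\deg_{\Gamma_0}f-1$, and so $|g|\geq\alpha_Yt-1-w$.

Let $k=\lceil t/\epsilon\rceil$ and let $\Gamma$ be a component of $H$ on $Z_k$.
Using (a), $m\leq e/j$ and $\ord_\Gamma H\geq1$ we get
$$ \ord_\Gamma g+\ord_\Gamma K_{Z_k/\PP}\geq\tfrac1j\ord_\Gamma f-1\geq-\big(t\varphi(\Gamma)+1\big)\ord_\Gamma H. $$
By \eqref{eq_phi} this implies $\dv g+D_k+(C_0+1)H+K_{Z_k/\PP}\geq0$.
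So $g$ is $(k,2C_0+1)$-integral by Lemma \ref{lem_divisors}(2), and Lemma \ref{lem_dictionary}(2) gives $c(\iota g)\leq t+C$.
\end{proof}

\begin{theorem}\label{thm_positive}
Let $M$ be of product type.
For every Riemannian metric there are constants $\alpha>0$ and $C$ such that $|d(t)-\alpha t|\leq C$ for all $t>0$.
In particular $d(t_1+t_2)\leq d(t_1)+d(t_2)+3C$.
\end{theorem}
\begin{proof}
Decompose $E_\infty$ as in Lemma \ref{lem_action}(3), with inclusions $\iota_\nu$ and projections $\rho_\nu$.
Let $\alpha$ be the largest of the numbers $\alpha_{Y_\nu}$ with $Y_\nu\neq\emptyset$.

Let $x\neq0$ be homogeneous with $c(x)\leq t$, and choose $\nu$ with $\rho_\nu x\neq0$.
If $Y_\nu=\emptyset$, the degree of $x$ is bounded.
Otherwise it differs from $|\rho_\nu x|$ by a fixed shift, and $|\rho_\nu x|\leq\alpha(t+C)$ by Proposition \ref{prop_main}.
This gives the upper bound.

For the lower bound choose $\nu$ with $\alpha_{Y_\nu}=\alpha$ and let $g$ be as in Lemma \ref{lem_root}.
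Since $\iota_\nu$ is injective in homology, $\iota_\nu g$ has a non-zero homogeneous component of degree at least $\alpha t-C$.
Its level is at most $t+C$.
Shifting $t$ by a constant gives the claim.
\end{proof}

\begin{remark}
We may replace $\Tr$ by the stalk at $(p,p)$ throughout, which replaces $\Lambda M$ by the based loop space.
The module $E_\infty$ is then free by Lemma \ref{lem_action}(1).
So for based loops Theorem \ref{thm_positive} holds on every pure manifold.
\end{remark}

Finally, we show that the dependence of the constant on the metric cannot be removed.

\begin{theorem}\label{thm_negative}
On $M=S^2\times S^4$ there is no constant $C$ such that \eqref{eq_eliashberg} holds for all Riemannian metrics.
\end{theorem}
\begin{proof}
Let $X\subseteq M$ be the graph of the Hopf map $S^3\to S^2$ over the equator $S^3\subseteq S^4$.
The inclusion of $X$ is homotopic to the Hopf map into $S^2\times\{\mathrm{pt}\}$.

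The model of $\Lambda S^2$ has generators $a,y,\bar a,\bar y$ with $dy=a^2$ and $d\bar y=-2a\bar a$.
The Hopf map induces the quotient by the ideal $(a,\bar a)$.
The differential raises the word length in $a,\bar a$ by exactly two, and it is non-zero on $\bar y^{j+1}$ and on $y\bar y^j$ for $j\geq0$.
So all cocycles of positive degree lie in this ideal, and
\begin{equation}\label{eq_hopf}
\Ho_i(\Lambda X)\to\Ho_i(\Lambda M)\quad\text{vanishes for } i>0.
\end{equation}
On the other hand, choose a base point on $X$ and generators $u\in\Ho_1(\Omega M)$ and $\zeta\in\Ho_2(\Omega X)$.
The Pontryagin product $u\zeta^j$ projects to a non-zero multiple of $u^{2j+1}\in\Ho_\bullet(\Omega S^2)=\QQ[u]$.
This class is detected by the cocycle $\bar a\bar y^j$ of $\Lambda S^2$.
Hence $u\zeta^j$ has non-zero image in $\Ho_{2j+1}(\Lambda M)$.

Vector bundles over $S^3$ are trivial, so $X$ has a tubular neighborhood $T=X\times\{\xi\in\mathbb R^3\mid|\xi|\leq5\}$.
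Choose a metric $g_1$ which equals $g_X+d\xi^2$ on $T$.
For $0<\lambda<1$ let $g_\lambda$ be equal to $g_1$ outside $T$ and to $\psi_\lambda(|\xi|)^2g_X+d\xi^2$ on $T$.
Here $\psi_\lambda$ is a smooth function with values in $[\lambda,1]$ which equals $\lambda$ on $[0,1]$ and $1$ on $[2,5]$.

Fix $0<\tau<1$ below the injectivity radius of $g_1$, and consider the loops with $\mathcal L\leq\tau$ for $g_\lambda$.
If such a loop starts outside $\{|\xi|<3\}$, it stays in the region where $g_\lambda=g_1$, and it can be contracted radially to its starting point.
We cut off this contraction by a function of the starting point which is $0$ for $|\xi|\leq3$ and $1$ outside $\{|\xi|<4\}$.
This deforms $\Lambda M^{\leq\tau}$ within $\Lambda M$ into $M\cup\Lambda T$.
In degrees above $6$ the homology of this union comes from $\Lambda T\simeq\Lambda X$.
By \eqref{eq_hopf} we get $d(\tau)=6$ for every $\lambda$.
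If \eqref{eq_eliashberg} held with one constant $C$, then
\begin{equation}\label{eq_iterate}
d(k\tau)\leq k(6+C)\qquad\text{for all } k \text{ and all } \lambda.
\end{equation}

Represent $u$ and $\zeta$ by cycles of based loops in $M$ and $X$, respectively, with $\mathcal L\leq\ell$ for $g_1$.
We have $g_\lambda\leq g_1$, and lengths in $X$ are multiplied by $\lambda$.
So the level of $u\zeta^j$ for $g_\lambda$ is at most $\ell+j\lambda\ell$.
Fix $k$ with $k\tau>2\ell$.
For $\lambda=1/j$ we obtain $d(k\tau)\geq2j+1$, which contradicts \eqref{eq_iterate} for large $j$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem_divisors}}\label{appendix}

In this appendix we construct the divisors $D_k$.
We use the notation of Section \ref{sec_divisors}.
For a model $\pi\colon Z\to\PP$ we have $R\pi_*\cO_Z=\cO_\PP=R\pi_*\cO_Z(K_{Z/\PP})$, since both varieties are smooth and the characteristic is zero.

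We represent the finite modules $P^k$ by finitely generated semifree ones.
The isomorphisms \eqref{eq_two} and \eqref{eq_three} are then given by chain maps in both directions with poles of bounded order along $H$, whose compositions are chain homotopic to a fixed power of $h$.
Such data can be restricted to $\PP$ and pulled back to any model without changing the constants.

\emph{Step 1: a local normal form.}
Over $\Aff$ the complex $\mathcal P^k$ is homotopy equivalent to $\cO\otimes V$.
So the sum of the ranks of its two differentials is constant on $\Aff$, and by semicontinuity both ranks are constant.
Hence each non-zero ideal of minors of these differentials is trivial over $\Aff$.
By Hironaka's theorem there is a model $\pi\colon Z_k\to\PP$ on which all of them become locally principal.

A matrix over a local domain whose ideals of minors are principal can be diagonalized.
In particular the kernels of the two differentials of $\pi^*\mathcal P^k$ are local direct summands.
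Choose complements, and diagonalize the map from each complement to the other kernel.
This shows that locally
\begin{equation}\label{eq_normal}
\pi^*\mathcal P^k\cong\cO\oplus\cO[1]\oplus\bigoplus\nolimits_i\big(\cO\xrightarrow{s_i}\cO\big),
\end{equation}
where the two-term complexes may have either parity and the $s_i$ are invertible over $\Aff$.

Let $\mathcal H$ be the cohomology sheaf of $\pi^*\mathcal P^k$.
By \eqref{eq_normal} the even and the odd part of $\mathcal H/\mathrm{torsion}$ are line bundles.
They are trivialized over $\Aff$, so they are of the form $\cO(D_k)$ and $\cO(D_k')$ for divisors supported at infinity.
This defines $D_k$, and by \eqref{eq_normal} the definition is compatible with pullback to higher models.
An even class in $\mathbb H(\PP,\mathcal P^k(mH))$ induces a section of $\mathcal H(mH)$, and hence one of $\cO(D_k+mH)$.
This proves (1).

\emph{Step 2: uniform bounds.}
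By \eqref{eq_two} a fixed power of $h$ on the cohomology sheaf of $\mathcal End(\pi^*\mathcal P^k)$ factors through a vector bundle.
So it annihilates the torsion of this sheaf.
By \eqref{eq_normal} the complex $\pi^*\mathcal P^k$ is locally a summand of $\mathcal End(\pi^*\mathcal P^k)$.
Hence the same power annihilates the torsion of $\mathcal H$.
Again by \eqref{eq_two}, the two odd elementary endomorphisms of $V$ extend to $\pi^*\mathcal P^k$ with poles of bounded order.
This gives $-CH\leq D_k-D_k'\leq CH$.

Put $\mathcal H'=\mathcal H(-D_k)$.
The two bounds give an integer $C_1$, independent of $k$, and morphisms
\begin{equation}\label{eq_sandwich}
\mathcal H'\to\cO(C_1H)\otimes V\to\mathcal H'(2C_1H),
\end{equation}
which are the identity over $\Aff$ and whose composition is the natural map.

\emph{Step 3: proof of \textup{(2)}.}
We have $\Ho^i(Z_k,\cO(mH))=0$ for $i>0$ and $m\geq0$.
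By \eqref{eq_sandwich} the map
$$ \Ho^i\big(Z_k,\mathcal H'(mH)\big)\to\Ho^i\big(Z_k,\mathcal H'((m+2C_1)H)\big) $$
vanishes for these $i$ and $m$.
Also by \eqref{eq_sandwich}, the section $1\otimes1$ over $\Aff$ extends to a section of $\mathcal H'(2C_1H)$.
Consider the spectral sequence from the cohomology of $\mathcal H'(mH)$ to the hypercohomology of $\pi^*\mathcal P^k(mH-D_k)$.
It has at most $r+1$ columns, and a differential of our section is annihilated when we increase $m$ by $2C_1$.
So for $m=C_2:=2(r+1)C_1$ the section survives.
We obtain a class
$$ \sigma\in\mathbb H\big(Z_k,\pi^*\mathcal P^k(C_2H-D_k)\big) $$
which restricts to $1\otimes1$ on the affine variety $\Aff$.

If $f$ is as in (2), it is a section of $\cO(D_k+mH+K_{Z_k/\PP})$.
The product $f\sigma$ lies in
$$ \mathbb H\big(Z_k,\pi^*\mathcal P^k((m+C_2)H+K_{Z_k/\PP})\big)=\mathbb H\big(\PP,\mathcal P^k((m+C_2)H)\big), $$
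where the equality is the projection formula.
It restricts to $f\otimes1$, so $f$ is $(k,m+C_2)$-integral.

\emph{Step 4: proof of \textup{(3)}.}
Let $\Gamma$ be a prime divisor at infinity and pull all complexes back to its discrete valuation ring.
Over this ring the cohomology modulo torsion of a tensor product is the tensor product of the cohomologies modulo torsion.
For the two sides of \eqref{eq_three} these are lattices in the space $V\otimes V$ over the function field.
On the line spanned by $1\otimes1$ they allow poles of order $\ord_\Gamma D_{k+l}$ and $\ord_\Gamma D_k+\ord_\Gamma D_l$, respectively.
By \eqref{eq_three} a fixed power of $h$ maps each lattice into the other.
So the two orders differ by at most $C\ord_\Gamma H$.
This proves (3), and we take $C_0$ to be an integer larger than $C$ and $C_2$. \qed

\end{document}
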